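\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb, amsfonts, url}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\Delta}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ent}{\operatorname{ent}}

\title{\textsf{The number and the typical shape of \\ fine mixed subdivisions of simplices}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A triangulation of $\D_{n-1}\times\D_{d-1}$, viewed as a fine mixed subdivision of $n\D_{d-1}$, has $n$ unit simplices and carries a permutation of $[n]$ on each edge of $n\D_{d-1}$. How many such subdivisions are there, and which simplices and permutations does a typical one have? We answer both questions asymptotically for every fixed $d\ge 3$.

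The number of triangulations is $\exp\big((\beta_d+o(1))\binom{n+d-2}{d-1}\big)$, where $\beta_d$ is the entropy of stepped surfaces in $\R^d$. All but an exponentially small fraction of them single out a cyclic order of the $d$ vertices. Their unit simplices are spread evenly along the corresponding cycle of edges, and their permutations have an explicit limit. It follows that for $d\ge4$ random flips need time $\exp(\Omega(n^{d-1}))$ to mix.
\end{abstract}

\section{\textsf{Introduction}}

Triangulations of a product of two simplices, or equivalently fine mixed subdivisions of a dilated simplex, appear in tropical geometry \cite{AD}, in the theory of generalized permutohedra \cite{Po}, and in the study of flag arrangements \cite{AB}. In the plane they are lozenge tilings. The purpose of this paper is to count them, and to describe almost all of them, in every dimension.

Ardila and Ceballos \cite{AC} studied two invariants of a fine mixed subdivision of $n\D_{d-1}$: its system of permutations $(\sigma_{ab})$ and the positions of its $n$ unit simplices. They asked which values these invariants can take. We consider the statistical form of their question: \textbf{Which system of permutations and which simplices does a typical subdivision have?} Up to relabeling and a small error, there turns out to be only one answer.

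\smallskip
\noindent\textbf{1.1. Earlier work.}
For $d=3$ the possible simplex positions were characterized by Ardila and Billey \cite{AB}, and the possible systems of permutations by Ardila and Ceballos \cite{AC}. The second characterization fails for $d=4$, as shown by Santos \cite{Sa13}; see also \cite{Oh}. On the enumerative side, Santos \cite{Sa05} proved that for fixed $d\geq3$ there are $n^{\Theta(n)}$ regular triangulations of $\D_{n-1}\times\D_{d-1}$ and at least $2^{\Omega(n^2)}$ triangulations in total. For $d=3$ he obtained the count $e^{\beta n^2/2+o(n^2)}$, where $\beta\approx0.323$ is the entropy of lozenge tilings. We know of no earlier determination of the exponential growth rate, or of the typical structure, for any fixed $d\ge4$. The paragraphs below follow the sections of the paper.

\smallskip
\noindent\textbf{1.2. The colors of a subdivision} are the $n$ summands of $n\D_{d-1}$. Each color cuts the simplex into $d$ regions. We show that near most points no color has three of its regions present.

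\smallskip
\noindent\textbf{1.3. Stepped surfaces} are the boundaries of monotone stacks of unit cubes in $\R^d$. We write $\beta_d$ for their entropy per unit face. Every stepped surface gives a fine mixed subdivision, and this yields a lower bound for the number of subdivisions.

\smallskip
\noindent\textbf{1.4. From subdivisions to stepped surfaces.} Conversely, a subdivision is locally encoded by one piece of stepped surface for each cycle of the complete graph $K_d$. Only the Hamiltonian cycles carry a significant amount of information. A cell contributes to at most one of them, because a Hamiltonian path lies in exactly one Hamiltonian cycle.

\smallskip
\noindent\textbf{1.5. The number of subdivisions} follows from this encoding.

\begin{quote}
\textbf{Theorem \ref{thm:count}.} (Enumeration Theorem)
\emph{For fixed $d\ge3$, the number of triangulations of $\D_{n-1}\times\D_{d-1}$ is $\exp\big((\beta_d+o(1))\binom{n+d-2}{d-1}\big)$.}
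\end{quote}

\smallskip
\noindent\textbf{1.6. Strands} are chains of cells that run down to a facet of the simplex. They carry a Hamiltonian cycle from one place to another. We prove that in a typical subdivision most strands are nearly straight.

\smallskip
\noindent\textbf{1.7. The limit shape.} Straight strands force the whole subdivision to use a single cycle, and they determine it up to a small error. This is our main result.

\begin{quote}
\textbf{Theorem \ref{thm:shape}.} (Limit Shape Theorem, short version)
\emph{In almost every subdivision of $n\D_{d-1}$, all but $o(n)$ of the unit simplices lie within $o(n)$ of evenly spaced points on a Hamiltonian cycle of edges. Up to a similar error, the permutation $\sigma_{ab}$ lists them in the order in which they are met by two travelers who leave $a$ together, go around the cycle in opposite directions at constant speeds, and reach $b$ together.}
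\end{quote}

Thus for $d\ge4$ a random subdivision breaks the symmetry of the simplex, by choosing one of $(d-1)!/2$ cycles. In a large tetrahedron, the unit simplices gather along four of the six edges.

\smallskip
\noindent\textbf{1.8. Flips} can change the chosen cycle only by passing through an exponentially small set. Liu \cite{Liu} proved that the flip graph of $\D_{n-1}\times\D_3$ is connected. By Corollary \ref{cor:flips}, sampling from it by flips takes time $\exp(\Omega(n^3))$.

\section{\textsf{Fine mixed subdivisions and their colors}}

\begin{remark}
The integer $d\ge3$ is fixed, and $\D=\D_{d-1}$ is the convex hull of the standard basis $e_1,\dots,e_d$. Implied constants depend only on $d$ and on any parameters shown as subscripts. Distances are measured in the maximum norm. Volume in a hyperplane $\sum y_a=n$ is normalized so that its lattice has covolume $1$. We write
\[
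V=\binom{n+d-2}{d-1}=(1+o(1))\operatorname{vol}(n\D).
\]
\end{remark}

We identify a face of $\D$ with a subset of $[d]$. A \emph{fine mixed cell} is a Minkowski sum $B_1+\dots+B_n$ of faces of $\D$ with $\sum\dim B_j=\dim\sum B_j=d-1$. A \emph{subdivision} will always be a face-to-face subdivision of $n\D$ into fine mixed cells, together with an ordering of the summands of each cell that agrees on common faces. By the Cayley trick, subdivisions correspond bijectively to triangulations of $\D_{n-1}\times\D_{d-1}$. Every face-to-face decomposition into fine mixed cells has exactly $n!$ such orderings \cite[Theorem 2.6]{Sa05}. We call the indices $j\in[n]$ \emph{colors}, and we reserve the word \emph{cell} for full-dimensional cells.

The next facts can be found in \cite[Sections 12 and 14]{Po}. The third is the comparability axiom of \cite{AD}.

\begin{prop}\label{prop:basic}
In a subdivision of $n\D$:
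\begin{enumerate}
\item Every lattice point $y$ of $n\D$ is a vertex. It has a well-defined decomposition $y=e_{t_y(1)}+\dots+e_{t_y(n)}$, and we call $t_y(j)$ the \emph{value} of color $j$ at $y$.
\item Every cell contains exactly one lattice translate of $\D$, and every lattice translate of $\D$ in $n\D$ lies in a cell. In particular there are $V$ cells.
\item Given lattice points $y,y'$, draw an arc $t_y(j)\to t_{y'}(j)$ for each color whose two values differ. The resulting directed multigraph on $[d]$ is acyclic.
\end{enumerate}
\end{prop}

Along the edge from $ne_a$ to $ne_b$ the colors change value from $a$ to $b$ one at a time. The order in which they do so is the permutation $\sigma_{ab}$. For each color $i$ there is one cell $x^i+\D$ with $B_i=[d]$, the \emph{$i$th simplex}. Ardila and Ceballos \cite[Theorem 7.1]{AC} proved that its position is
\begin{equation}\label{eq:AC}
x^i_a=\#\{j: i\text{ precedes }j\text{ in }\sigma_{ab}\text{ for every }b\ne a\}.
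\end{equation}

\begin{lem}\label{lem:mono}
Let $y,y'$ be lattice points of $n\D$.
\begin{enumerate}
\item The maps $t_y$ and $t_{y'}$ differ on $O(|y-y'|)$ colors.
\item If $y'_b\le y_b$ for all $b\ne a$, then $t_y(j)=a$ implies $t_{y'}(j)=a$.
\end{enumerate}
\end{lem}

\begin{proof}
In the multigraph of Proposition \ref{prop:basic}, indegree minus outdegree at $b$ equals $y'_b-y_b$. Being acyclic, it decomposes into $\frac12\sum_b|y'_b-y_b|$ directed paths, each ending at some $b$ with $y'_b>y_b$. This gives (1). In case (2) all the paths end at $a$, so no arc leaves $a$.
\end{proof}

\begin{lem}\label{lem:triple}
Fix an integer $R\ge1$. For all but $O_R(n^{d-2})$ lattice points $y$ of $n\D$, every color takes at most two values within distance $R$ of $y$.
\end{lem}

\begin{proof}
We may discard the points having a coordinate smaller than $R$. By Lemma \ref{lem:mono}, if color $j$ takes the value $a$ within distance $R$ of $y$, then $t_z(j)=a$ for every $z$ with $z_k\le y_k-R$ for all $k\ne a$.

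Suppose that $j$ takes three values $a,b,c$ within distance $R$ of $y$, and the same three within distance $R$ of $y'$, where $y$ and $y'$ agree outside the coordinates $a,b,c$. After permuting these letters and possibly exchanging $y$ and $y'$, we have $y'_b\le y_b$ and $y'_c\le y_c$. The point $z=y'-R\one+dRe_b$ has $t_z(j)=b$. If $y_b-y'_b\ge dR$, then comparing $z$ with $y$ also gives $t_z(j)=a$. Hence $y_b-y'_b<dR$, and likewise $y_c-y'_c<dR$.

So for each color and each triple $a,b,c$, there are $O(R^2)$ such points in each of the $O(n^{d-3})$ planes obtained by fixing the other coordinates. Summing over the $n$ colors proves the lemma.
\end{proof}

\section{\textsf{Stepped surfaces}}

\subsection{\textsf{Entropy and flatness}}

\begin{definition}
A \emph{stepped surface} in $\R^k$ is the boundary of a set $I+\R^k_{\ge0}$, with $I\subset\Z^k$, which is neither empty nor all of $\R^k$.
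\end{definition}

A stepped surface meets each line parallel to $\one=(1,\dots,1)$ exactly once. It is a union of unit lattice cubes of dimension $k-1$, which we call \emph{plates}. Their facets are \emph{ridges}, and every ridge lies in exactly two plates.

\begin{lem}\label{lem:extend}
Let $P\subset\Z^k$ be a nonempty finite set, no point of which exceeds another in every coordinate. Then some stepped surface contains $P$ and every unit lattice cube, of any dimension, whose vertices are in $P$.
\end{lem}

\begin{proof}
The boundary of $P+\R^k_{\ge0}$ is the zero set of $z\mapsto\max_{w\in P}\min_i(z_i-w_i)$. This function is nondecreasing in each coordinate and vanishes on $P$.
\end{proof}

Now let $k=d$. Project $\R^d$ along $\one$ onto $H=\{\sum y_a=0\}$ by the linear map $\pi(e_a)=e_{a+1}-e_a$, with indices modulo $d$. The plates of a stepped surface $\Sigma$ project to parallelepipeds of volume $1$, called \emph{tiles}, which form a face-to-face tiling of $H$. The \emph{height function} of $\Sigma$ is given by $f(\pi z)=z_1+\dots+z_d$ for $z\in\Sigma$. The tiling determines $f$ up to a constant. These tilings are the generalized lozenge tilings of Linde, Moore and Nordahl \cite{LMN}.

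Let $Q_\ell=\{y\in H:0<y_a<\ell\text{ for }a<d\}$, an open box of volume $\ell^{d-1}$. An \emph{$\ell$-patch} is the set of tiles of such a tiling that meet $Q_\ell$. The number $M_\ell$ of $\ell$-patches satisfies $M_\ell\le M_m^{\lceil\ell/m\rceil^{d-1}}$, so we may define the \emph{entropy}
\[
\beta_d=\lim_{\ell\to\infty}\ell^{1-d}\log M_\ell .
\]
We have $\beta_d\ge(\log2)/d$. Indeed, on the surface with heights in $[0,d-1]$ one can add a cube independently at each lattice point of height $0$. The constant $\beta_3\approx0.323$ is the entropy of lozenge tilings, and simulations in \cite{WMDB} suggest $\beta_4\approx0.214$.

We need one result from the theory of random surfaces. Let $\mathcal S$ be the simplex of linear functions $s$ on $H$ with $s(\pi e_a)\le1$ for all $a$. Permutations of the coordinates of $\R^d$ preserve the class of stepped surfaces, and act on $\mathcal S$ with $0$ as the only common fixed point. Let $\mathcal G$ be the compact set of Lipschitz functions $g$ on the closure of $Q_1$ with $g(0)=0$ and $\nabla g\in\mathcal S$ almost everywhere. Each $\ell$-patch has a rescaled height function $(f(\ell y)-f(0))/\ell$ in $\mathcal G$. Let $M_\ell(g,\eta)$ count the $\ell$-patches for which this function is uniformly within $\eta$ of $g$.

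\begin{theorem}[Variational principle \cite{Sh,La,LT}]\label{thm:vp}
There is a concave function $\ent:\mathcal S\to\R$, invariant under permutations of the coordinates and strictly concave on the interior of $\mathcal S$, such that for every $g\in\mathcal G$
\[
\lim_{\eta\to0}\ \limsup_{\ell\to\infty}\ \ell^{1-d}\log M_\ell(g,\eta)=\int_{Q_1}\ent(\nabla g).
\]
\end{theorem}

The function $-\ent$ is the surface tension. The case $d=3$ goes back to Cohn, Kenyon and Propp \cite{CKP}, and the general framework to Sheffield \cite{Sh}. Strict concavity for these surfaces in all dimensions is due to Lammers \cite{La}.

Call an $\ell$-patch \emph{$\eps$-flat} if its height function varies by at most $\eps\ell$ on $Q_\ell$.

\begin{lem}\label{lem:flat}
For every $\eps>0$ there is $\delta\in(0,\beta_d)$ such that, for large $\ell$, at most $\exp((\beta_d-\delta)\ell^{d-1})$ of the $\ell$-patches are not $\eps$-flat.
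\end{lem}

\begin{proof}
By symmetry and strict concavity, $\ent$ attains its maximum only at $0$. Taking $g=0$ in Theorem \ref{thm:vp} shows $\ent(0)\le\beta_d$. So every nonconstant $g\in\mathcal G$ has a neighborhood in which the number of patches grows at a rate smaller than $\beta_d$. Finitely many of these neighborhoods cover the compact set of functions in $\mathcal G$ that vary by at least $\eps$.
\end{proof}

\subsection{\textsf{From stepped surfaces to subdivisions}}

The following construction combines cells of the $d$ cyclic shifts of the staircase subdivision. In this respect it resembles the Dyck path triangulation of Ceballos, Padrol and Sarmiento \cite{CPS}.

\begin{prop}\label{prop:lower}
There are at least $\exp((\beta_d-o(1))V)$ subdivisions of $n\D$.
\end{prop}

\begin{proof}
Translate the tiling of a stepped surface by $ne_d$ and intersect its tiles with $n\D$. This decomposes $n\D$ face to face, and we claim that the full-dimensional pieces are fine mixed cells. By cyclic symmetry it suffices to treat a tile with edge directions $e_{a+1}-e_a$ for $a<d$. In the coordinates $s_a=y_1+\dots+y_a$ this tile is a cube $\prod_{a<d}[m_a,m_a+1]$, and $n\D$ is the set $0\le s_1\le\dots\le s_{d-1}\le n$. Put $m_0=0$ and $m_d=n-1$. The intersection has full dimension exactly when $m_0\le m_1\le\dots\le m_d$. It is then the fine mixed cell with summands $B_j=\{a:m_{a-1}\le j-1\le m_a\}$.

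It remains to count the subdivisions so obtained. Apply Proposition \ref{prop:basic}(2) inside arbitrarily large simplices. It shows that a tiling is equivalent to a function on the lattice, which assigns to $x$ the shape of the tile containing $x+\D$. The subdivision determines this function on the set $E$ of positions whose coordinates all exceed $d$, and $|E|=(1-o(1))V$. Let $M(E)$ be the number of restrictions of such functions to $E$.

An $\ell$-patch is determined by the values of the function on the positions within bounded distance of a box of side $\ell$. As $\ell\to\infty$, these positions meet $(1+o(1))\ell^{d-1}$ translates of $E$, and each position lies in $|E|$ of them. Shearer's inequality \cite{CGFS} gives $M_\ell^{|E|}\le M(E)^{(1+o(1))\ell^{d-1}}$. Hence $\log M(E)\ge\beta_d|E|$.
\end{proof}

\section{\textsf{From subdivisions to stepped surfaces}}\label{sec:windows}

Fix an integer $L$. Divide the affine span of $n\D$ into a grid of lattice translates of $Q_L$, called \emph{windows}. The \emph{pattern} of a subdivision in a window $W$ is the set of cells that meet $W$, regarded as polytopes without labels. We call $W$ \emph{pure} if $W\subset n\D$ and every color takes at most two values on the vertices of these cells. By Lemma \ref{lem:triple}, all but $O_L(n^{d-2})$ of the windows that meet $n\D$ are pure. In this section $W$ is a pure window.

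A cell whose summands are points and segments is a parallelepiped of volume $1$. Its segments form a spanning tree of $K_d$, the \emph{tree} of the cell. Every cell meeting $W$ is of this kind.

We lift the pattern to a lattice of higher dimension, in the manner of de Bruijn \cite{dB}. Let $y^0$ be the corner of $W$ corresponding to the origin of $Q_L$. For each vertex $y$ of the pattern and $a\ne b$, put
\[
h_{ab}(y)=\#\{j:t_{y^0}(j)=a,\ t_y(j)=b\}-\#\{j:t_{y^0}(j)=b,\ t_y(j)=a\}.
\]
Then $h_{ba}=-h_{ab}$, and $h_{ab}=O(L)$ by Lemma \ref{lem:mono}. Since $W$ is pure, $h_{ab}(y')-h_{ab}(y)$ is the net number of colors that change from $a$ to $b$ between $y$ and $y'$. This has two consequences.

First, a step $e_b-e_a$ along an edge of the pattern raises $h_{ab}$ by $1$ and changes no other coordinate except $h_{ba}$. So $h$ depends only on the pattern. It maps the vertices of a cell with tree $\tau$ to the vertices of a unit cube in the coordinate directions given by $\tau$. We extend $h$ affinely to each cell.

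Second, choose a direction and a first edge for each cycle $\gamma$ of $K_d$. If $\gamma$ has length $k$, let $h_\gamma\in\R^k$ list the coordinates $h_{ab}$ along its directed edges. By Proposition \ref{prop:basic}(3),
\begin{equation}\label{eq:anti}
\text{no two vertices }y,y'\text{ have }h_\gamma(y')>h_\gamma(y)\text{ in every coordinate.}
\end{equation}
By Lemma \ref{lem:extend}, $h_\gamma$ maps the pattern into a stepped surface $\Sigma_\gamma\subset\R^k$ through the origin.

\begin{definition}
A \emph{$\gamma$-cell} is a parallelepiped cell whose tree contains all edges of $\gamma$ but one. The map $h_\gamma$ sends each $\gamma$-cell that meets $W$ to a plate of $\Sigma_\gamma$. We write $F_\gamma$ for the set of these plates.
\end{definition}

\begin{lem}\label{lem:determine}
The pattern of a pure window is determined by the sets $F_\gamma$, for all cycles $\gamma$, together with one of its cells having $y^0$ as a vertex.
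\end{lem}

\begin{proof}
Take two patterns with the same data, and let $h,h'$ be their lifts. Suppose they share a cell $C$ on which $h=h'$, and let $G$ be a facet of $C$ that meets $W$. The edge directions of $G$ form a forest $\varphi$ with two components $A$ and $B$. The cells beyond $G$ in the two patterns lie on the same side of it. After naming the components suitably, they are
\[
D=G+[0,e_b-e_a],\qquad D'=G+[0,e_{b'}-e_{a'}],\qquad a,a'\in A,\quad b,b'\in B .
\]
Suppose $(a,b)\ne(a',b')$. Then $\varphi\cup\{ab,a'b'\}$ contains a unique cycle $\gamma$, and $D,D'$ are both $\gamma$-cells. Reversing $\gamma$ only negates and reorders the coordinates of $h_\gamma$, so assume that it passes through $a\to b$ and $b'\to a'$. Choose a vertex $y$ of $D$ maximizing all coordinates of $h_\gamma$, and a vertex $y'$ of $D'$ minimizing all coordinates of $h'_\gamma$. Then $h_\gamma(y)-h'_\gamma(y')=\one$. Both points are vertices of plates in $F_\gamma$, which contradicts \eqref{eq:anti}.

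Hence $D=D'$, and $h=h'$ on this cell. The cells of a pattern are connected through facets that meet the open convex set $W$, so the two patterns coincide.
\end{proof}

A ridge of $\Sigma_\gamma$ is \emph{free} if exactly one of its two plates belongs to $F_\gamma$.

\begin{lem}\label{lem:ridges}
Let $\gamma$ be a Hamiltonian cycle. Distinct $\gamma$-cells meeting $W$ give distinct plates, and $\Sigma_\gamma$ has $O(L^{d-2})$ free ridges.
\end{lem}

\begin{proof}
If $C\ne C'$ give the same plate, they have the same tree $\tau$, and $h(C')=h(C)+u$ with $u\ne0$ vanishing on $\tau$. Say $u_{ab}>0$. We can choose vertices $y\in C$ and $y'\in C'$ such that $h(y')-h(y)$ equals $1$ on each edge of the path from $b$ to $a$ in $\tau$. This violates \eqref{eq:anti} for the cycle formed by that path and $ab$.

Next let $G$ be a facet of a $\gamma$-cell $C$ of the pattern. Cross $G$ into the next cell, leave that cell through the opposite facet, and continue for as long as the cells meet $W$. The facets we cross are translates of $G$ and advance in a fixed transversal direction, so the walk never repeats a cell. If a cell on the walk is not a $\gamma$-cell, then its additional edge is not in $\gamma$, and its entrance and exit have the same image under $h_\gamma$. So if the walk meets another $\gamma$-cell, the first one gives a second plate of $F_\gamma$ containing $h_\gamma(G)$.

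Thus if $h_\gamma(G)$ is free, the walk leaves the pattern without meeting another $\gamma$-cell. The exit facet determines $(C,G)$, by walking backwards. It lies within bounded distance of the boundary of $W$, so there are $O(L^{d-2})$ possibilities.
\end{proof}

\section{\textsf{The number of subdivisions}}

\begin{theorem}[Enumeration Theorem]\label{thm:count}
For fixed $d\ge3$ and $n\to\infty$, the number of triangulations of $\D_{n-1}\times\D_{d-1}$ is
\[
\exp\left((\beta_d+o(1))\binom{n+d-2}{d-1}\right).
\]
\end{theorem}

We prove a stronger upper bound, which we will also use for the limit shape. Fix $\eps>0$, and take $\delta$ from Lemma \ref{lem:flat}. We will choose $\ell$ large, then $L$ large in terms of $\ell$, and then $n$ large in terms of $L$.

Divide $H$ into a grid of translates of $Q_\ell$, called \emph{boxes}. Given a pure window and a Hamiltonian cycle $\gamma$, a box is \emph{full} if all plates of $\Sigma_\gamma$ whose projections meet it belong to $F_\gamma$. It is \emph{empty} if none of them do, and \emph{partial} otherwise.

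\begin{definition}
A cell meeting a pure window is \emph{good} for that window if it is a $\gamma$-cell for a Hamiltonian cycle $\gamma$, and its plate projects into a full box whose patch is $\eps$-flat. A cell of a subdivision is \emph{good} if it is good for some pure window, and \emph{bad} otherwise.
\end{definition}

\begin{lem}\label{lem:patterns}
Let $\eta>0$. If $\ell$ is large and $L$ is large in terms of $\ell$, then for every $g$ a pure window has at most
\[
\exp\big((\beta_d-\delta+\eta)L^{d-1}+\delta g\big)
\]
possible patterns with exactly $g$ good cells.
\end{lem}

\begin{proof}
We count the data in Lemma \ref{lem:determine}. There are $O(1)$ choices for the cell at $y^0$.

Let $\gamma$ have length $k<d$. Given a lattice point $z$ of $\Sigma_\gamma$, the surface contains either $z+e_i$ or $z+e_i-\one$, and similarly in the direction $-e_i$. So there are $\exp(O(L^{k-1}))$ possibilities for the part of $\Sigma_\gamma$ within distance $O(L)$ of the origin, and $\exp(O(L^{k-1}))$ for the subset $F_\gamma$ of its plates. All short cycles together contribute $\exp(O(L^{d-2}))$.

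Let $\gamma$ be Hamiltonian. The projection of $F_\gamma$ lies in a fixed block of $O((L/\ell)^{d-1})$ boxes. We record:
\begin{enumerate}
\item The height of $\Sigma_\gamma$ at each corner of each box, and whether each box is empty, partial, full and $\eps$-flat, or full and not $\eps$-flat. Heights at neighboring corners differ by $O(\ell)$, so there are $\exp(O((L/\ell)^{d-1}\log\ell))$ choices.
\item The plates of $F_\gamma$ over each partial box. A partial box meets the projection of a free ridge. By Lemma \ref{lem:ridges} there are $O(L^{d-2})$ partial boxes, and hence $\exp(O_\ell(L^{d-2}))$ choices.
\item The patch in each full box.
\end{enumerate}
These records determine $F_\gamma$. For suitable $\ell$ and $L$, all choices other than (3) contribute at most $\exp(\eta L^{d-1}/2)$.

Let $m$ be the number of full boxes, summed over all Hamiltonian cycles, and let $m'$ count the $\eps$-flat ones. Each full box contains $(1-O(1/\ell))\ell^{d-1}$ tiles, each coming from a cell of the pattern. A tree is contained in at most one Hamiltonian cycle, so no cell is used twice, even by different cycles. The pattern has $(1+O(1/L))L^{d-1}$ cells. Therefore
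\[
m\ell^{d-1}\le(1+O(1/\ell))L^{d-1},\qquad m'\ell^{d-1}\le(1+O(1/\ell))\,g .
\]
By Lemma \ref{lem:flat}, the logarithm of the number of choices in (3), for all Hamiltonian cycles together, is at most
\[
m'\log M_\ell+(m-m')(\beta_d-\delta)\ell^{d-1}\le(\beta_d-\delta+\eta/2)L^{d-1}+\delta g
\]
when $\ell$ is large.
\end{proof}

\begin{prop}\label{prop:upper}
Let $\eta>0$ and $0\le\lambda\le1$. If $\ell$, $L$ and $n$ are large, in this order, then the number of subdivisions of $n\D$ with at most $\lambda V$ good cells is at most
\[
\exp\big((\beta_d-(1-\lambda)\delta+2\eta)V\big).
\]
\end{prop}

\begin{proof}
A subdivision is determined by its patterns and one of $n!$ labelings. There are $O_L(n^{d-2})$ windows that meet $n\D$ and are not pure, each with $O_L(1)$ possible patterns. The labeling, the location of these windows, and their patterns contribute $e^{o(V)}$.

There are at most $V/L^{d-1}$ pure windows. Choosing the number $g_W$ of good cells for each contributes $\exp(O(VL^{1-d}\log L))$. Only $O(V/L)$ cells meet more than one window, so $\sum_Wg_W\le\lambda V+O(V/L)$. Now multiply the bounds of Lemma \ref{lem:patterns}.
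\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The lower bound is Proposition \ref{prop:lower}. For the upper bound take $\lambda=1$ in Proposition \ref{prop:upper}, with $\eta$ arbitrarily small.
\end{proof}

\begin{remark}
Theorem \ref{thm:count} does not depend on Theorem \ref{thm:vp}. To prove it alone, one can declare every patch flat and take $\delta=0$.
\end{remark}

\section{\textsf{Strands}}

We now turn flatness, which is a local property, into a statement on the scale of the whole simplex. Let $\gamma$ be a Hamiltonian cycle, and number the vertices so that $\gamma=(1,2,\dots,d)$. Indices are read modulo $d$.

For $a\in[d]$, a \emph{$(\gamma,a)$-cell} is a parallelepiped cell whose tree consists of the path $\gamma\setminus a$ and one more edge $ab$. It is a $\gamma$-cell if $b=a\pm1$. Otherwise its tree is not a path, and the cell is bad. A $(\gamma,a)$-cell has a top facet in a hyperplane $y_a=m+1$ and a bottom facet in $y_a=m$. The bottom is the translate of the top by $e_b-e_a$.

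\begin{lem}\label{lem:down}
If the bottom of a $(\gamma,a)$-cell lies in $y_a=m$ with $m>0$, then it is the top of another $(\gamma,a)$-cell.
\end{lem}

\begin{proof}
The bottom is not on the boundary of $n\D$. Each of its summands either equals $\{a\}$ or does not contain $a$. The cell beyond it is obtained by adding one element to one summand, and has points with $y_a<m$. So a summand $\{a\}$ is replaced by a segment $\{a,b'\}$.
\end{proof}

The $(\gamma,a)$-cells therefore split into chains, which we call \emph{$(\gamma,a)$-strands}. Each has at most $n$ cells and ends on the facet $y_a=0$, so there are $O(n^{d-2})$ strands. Follow a vertex down a strand. At each step exactly one color changes its value, from $a$ to some $b_i$. Put
\[
v_a=\tfrac12(e_{a-1}+e_{a+1})-e_a ,
\]
and define the \emph{deviation} of the strand to be
\[
\max_{p\le q}\Big|\sum_{i=p}^q\big(e_{b_i}-e_a-v_a\big)\Big| .
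\]
If the deviation is $o(n)$, then any $m$ consecutive steps have total displacement $mv_a+o(n)$, and each of $a-1$ and $a+1$ occurs $m/2+o(n)$ times among the $b_i$.

\begin{definition}
A subdivision is \emph{$\rho$-straight} if
\begin{enumerate}
\item all but $\rho V$ of its cells are $\gamma$-cells for some Hamiltonian cycle $\gamma$, which may depend on the cell, and
\item for each $\gamma$ and $a$, the $(\gamma,a)$-strands of deviation greater than $\rho n$ contain at most $\rho V$ cells.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:straight}
For every $\rho>0$ there is $c>0$ such that, for large $n$, all but a fraction $e^{-cV}$ of the subdivisions of $n\D$ are $\rho$-straight.
\end{prop}

\begin{proof}
Let $\eps$ be small in terms of $\rho$. Apply Proposition \ref{prop:upper} with $\lambda=1-\eps$ and $\eta=\eps\delta/4$, taking $L\ge\ell\ge1/\eps$. By Proposition \ref{prop:lower}, all but a fraction $e^{-cV}$ of the subdivisions have at most $\eps V$ bad cells. We show that these are $\rho$-straight. Condition (1) is clear.

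Fix $\gamma$ and $a$. Mark every cell within distance $2d$ of the boundary of a window. Also mark every good cell whose tile is within distance $2d$ of the boundary of its box. There are $O(V/\ell^{d-1})$ full boxes in all, and distinct $\gamma$-cells of a window give distinct tiles. So $O(V/\ell)$ cells are marked. Deleting them cuts the $(\gamma,a)$-strands into $O(V/\ell)$ segments, each contained in one window.

Consider a segment that contains a good cell. Its window is pure, and that cell is a $\gamma$-cell. As in the proof of Lemma \ref{lem:ridges}, consecutive $\gamma$-cells of the segment give adjacent plates of $\Sigma_\gamma$. Since none of them is marked, they are all good and all project into the same box. Along the segment, a step with $b_i=a+1$ raises $h_{a,a+1}$ by $1$. A step with $b_i=a-1$ lowers $h_{a-1,a}$ by $1$, and the other steps do not change $h_\gamma$. The patch is $\eps$-flat, so on any part of the segment the numbers of steps of the first two kinds differ by at most $\eps\ell$.

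Thus each segment contributes at most $\eps\ell$ to the deviation of its strand, plus $O(1)$ for each of its bad cells. Each marked cell contributes $O(1)$. The deviations of all $(\gamma,a)$-strands add up to
\[
O(\eps\ell\cdot V/\ell)+O(\eps V)+O(V/\ell)=O(\eps V).
\]
So the strands of deviation greater than $\rho n$ number $O(\eps V/(\rho n))$, and contain $O(\eps V/\rho)$ cells. This is at most $\rho V$ for small $\eps$.
\end{proof}

\section{\textsf{The limit shape}}

\subsection{\textsf{The circular model}}

In the limit, the colors are the points of the circle $\R/\Z$. For $y\in\D$ define numbers $\theta_b(y)$, $b\in\Z$, by
\[
\theta_0(y)=\frac1d\sum_{c=1}^d c\,y_c,\qquad \theta_b(y)-\theta_{b-1}(y)=y_b ,
\]
where the index of $y$ is read modulo $d$. Then $\theta_{b+d}=\theta_b+1$, so these numbers cut the circle into arcs of lengths $y_1,\dots,y_d$. We put
\[
T_y(\xi)=b\quad\text{if}\quad \xi\in(\theta_{b-1}(y),\theta_b(y)]\pmod 1 .
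\]
We will use two identities, both immediate from the definition. Adding $2sv_a$ to $y$ raises $\theta_{a-1}$ by $s$, lowers $\theta_a$ by $s$, and fixes the other cut points. At the vertices of $\D$,
\begin{equation}\label{eq:vertices}
\theta_b(e_c)=c/d\qquad\text{for }b<c\le b+d .
\end{equation}

Let $\Gamma:\R/\Z\to\D$ traverse the polygon $e_1e_2\cdots e_de_1$ at constant speed, with $\Gamma(a/d)=e_a$. For $a\ne b$, let $r_{ab}:\R/\Z\to[0,1]$ be the function that is $0$ at $a/d$, is $1$ at $b/d$, and is affine on the two arcs between these points.

\begin{theorem}[Limit Shape Theorem]\label{thm:shape}
For every $d\ge3$ and $\eps>0$ there is $c>0$ such that, for large $n$, all but a fraction $e^{-cn^{d-1}}$ of the subdivisions of $n\D_{d-1}$ have the following properties after a renumbering of the vertices and the colors.
\begin{enumerate}
\item At every lattice point $y$, we have $t_y(j)=T_{y/n}(j/n)$ for all but $\eps n$ colors $j$.
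\item For all but $\eps n$ colors $j$, the place of $j$ in each permutation $\sigma_{ab}$ is within $\eps n$ of $n\,r_{ab}(j/n)$.
\item For all but $\eps n$ colors $j$, the position $x^j$ of the $j$th simplex is within $\eps n$ of $n\,\Gamma(j/n)$.
\item All but $\eps V$ cells are parallelepipeds whose edges are parallel to sides of the polygon $\Gamma$.
\end{enumerate}
\end{theorem}

\subsection{\textsf{A characterization of the circular model}}

In this subsection, relations between events hold up to null sets.

\begin{lem}\label{lem:rigid}
For each $y\in\D$ let $A_1(y),\dots,A_d(y)$ be a partition of a fixed probability space, with $\mathbb P(A_b(y))=y_b$ and with indicator functions continuous in $y$ in the $L^1$ norm. Suppose that
\begin{equation}\label{eq:grow}
A_b(y)\subseteq A_b(y+sv_a)\qquad\text{for $y$ interior, } b\ne a,\ 0<s<y_a .
\end{equation}
Then there is a uniform random variable $\xi$ in $\R/\Z$ with $A_b(y)=\{T_y(\xi)=b\}$ for all $b$ and $y$.
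\end{lem}

\begin{proof}
\textit{Step 1: separating the variables.} If $a\notin\{b-1,b,b+1\}$, the two sides of \eqref{eq:grow} have the same probability and are equal. These $d-3$ vectors $v_a$ span the directions along which $\theta_{b-1}$ and $\theta_b$ are constant. So the indicator of $A_b(y)$ is a function $\Phi(p,q)$ of $p=\theta_{b-1}(y)$ and $q=\theta_b(y)$, with values in $L^1$. By \eqref{eq:vertices}, its domain is the triangle with apex $(\frac bd,\frac bd+1)$ and base $\{(p,p):\frac{b+1}d\le p\le\frac{b-1}d+1\}$.

Let $y$ be interior and $s,s'>0$ small. Moving by $2sv_{b+1}$ raises $q$ by $s$ and fixes $p$. By \eqref{eq:grow}, it adds to $A_b(y)$ a subset of $A_{b+1}(y)$ of probability $s$. Moving by $2s'v_{b-1}$ lowers $p$ by $s'$ and fixes $q$. It adds a subset of $A_{b-1}(y)$ of probability $s'$. These two subsets are disjoint. Making both moves adds both of them, by \eqref{eq:grow}, and nothing else, by comparing probabilities. Hence
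\[
\Phi(p-s',q+s)-\Phi(p-s',q)=\Phi(p,q+s)-\Phi(p,q).
\]
The domain is convex, so $\Phi(p,q)=G(q)-G'(p)$ for functions $G,G'$ with values in $L^1$. Over a short interval, the increment of either function is the indicator of an event whose probability is the length of the interval. The identity extends to the closed triangle by continuity.

\textit{Step 2: one variable for each $b$.} On the base of the triangle $\Phi=0$. So $G$ and $G'$ agree where both are defined, and together they form one nondecreasing function $G$ on $[\frac bd,\frac bd+1]$. Normalize it by $G(\frac bd)=0$. At the apex $\Phi=1$, so $G(\frac bd+1)=1$. Thus the $G(q)$ are the indicators of an increasing family of events of probability $q-\frac bd$. It follows that there is a random variable $\xi_b$, uniform on $(\frac bd,\frac bd+1)$, with
\[
A_b(y)=\{\theta_{b-1}(y)<\xi_b<\theta_b(y)\}.
\]
Setting $\xi_{b+d}=\xi_b+1$ makes this valid for all $b\in\Z$.

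\textit{Step 3: comparing the variables.} Let $y$ be interior and $q=\theta_b(y)$. When we move by $2sv_{b+1}$, whatever $A_b$ gains is lost by $A_{b+1}$. So
\[
\{q<\xi_b<q+s\}\subseteq\{q<\xi_{b+1}<q+s\}\cup\{\theta_{b+1}(y)-s<\xi_{b+1}<\theta_{b+1}(y)\}.
\]
Apply this also to a second interior point with the same $\theta_b$ and a different $\theta_{b+1}$. For small $s$ we obtain $\{q<\xi_b<q+s\}=\{q<\xi_{b+1}<q+s\}$, and the bound on $s$ is locally uniform in $q$. So $\xi_b=\xi_{b+1}$ whenever either lies in $J_b=(\frac{b+1}d,\frac bd+1)$, the interior of the range of $\theta_b$.

In the remaining case $\xi_b$ lies in $(\frac bd,\frac{b+1}d)$. This interval is contained in each of $J_{b-1},\dots,J_{b-d+1}$, so
\[
\xi_b=\xi_{b-1}=\dots=\xi_{b-d+1}=\xi_{b+1}-1 .
\]
All the $\xi_b$ are therefore congruent modulo $1$, and their common class is $\xi$.
\end{proof}

\subsection{\textsf{From straight strands to the circular model}}

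\begin{proof}[Proof of Theorem \ref{thm:shape}]
By Proposition \ref{prop:straight}, it suffices to find $\rho>0$ such that, for large $n$, every $\rho$-straight subdivision satisfies (1)--(4). If there were none, we would have a sequence of $\rho_n$-straight counterexamples with $n\to\infty$ and $\rho_n\to0$. We show that a subsequence satisfies (1)--(4) with $o(1)$ in place of $\eps$, which is a contradiction.

\textit{Step 1: passing to a limit.} Along a subsequence, there is a fixed Hamiltonian cycle $\gamma$ such that at least $V/d!$ cells are $\gamma$-cells. Number the vertices so that $\gamma=(1,\dots,d)$. Say that a $\gamma$-cell has \emph{type} $a$ if its tree omits the edge $\{a,a+1\}$. Place a mass $1/V$ at the center of each cell of type $a$, and rescale by $1/n$. We may assume that these measures converge weakly to a measure $\mu_a$ on $\D$. Let $K_a$ be its support. Each $\mu_a$ is bounded by a multiple of Lebesgue measure, and they do not all vanish. So some $K_a$ contains an interior point of $\D$.

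For $y\in\D$, consider the value of a uniformly random color at a lattice point of $n\D$ nearest to $ny$. We may assume that these random variables converge jointly in distribution for rational $y$, to variables $X_y$ on some probability space. By Lemma \ref{lem:mono},
\[
\mathbb P(X_y\ne X_{y'})=O(|y-y'|).
\]
So both the family $X_y$ and the convergence extend to all $y\in\D$. The events $A_b(y)=\{X_y=b\}$ have probability $y_b$.

\textit{Step 2: following strands.} Let $y\in K_{a-1}\cup K_a$ be interior, let $0<s<y_a$, and put $y'=y+sv_a$. We claim that
\begin{equation}\label{eq:claim}
y'\in K_{a-1}\cap K_a\qquad\text{and}\qquad A_b(y)\subseteq A_b(y')\ \text{ for all }b\ne a .
\end{equation}
Fix a small $r>0$. The $\gamma$-cells of types $a-1$ and $a$ are $(\gamma,a)$-cells. For some $\kappa>0$ and all large $n$, at least $2\kappa V$ of them lie within distance $rn$ of $ny$. A strand has at most $n$ cells. So at least $\kappa V/n$ strands of deviation at most $\rho_nn$ pass within $rn$ of $ny$.

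By Lemma \ref{lem:down}, each of these strands continues down to the facet $y_a=0$. Since its deviation is $o(n)$, it passes within $O(rn)$ of $ny'$, and has at least $rn$ cells of each of the types $a-1$ and $a$ within distance $O(rn)$ of $ny'$. Thus $\mu_{a-1}$ and $\mu_a$ both give positive mass to a ball of radius $O(r)$ around $y'$.

Along any one of these strands, only colors with value $a$ change. By Lemma \ref{lem:mono}, $\mathbb P(A_b(y)\setminus A_b(y'))=O(r)$ for $b\ne a$. Letting $r\to0$ proves \eqref{eq:claim}.

\textit{Step 3: filling the simplex.} Letting $s\to0$ in \eqref{eq:claim} shows that all the $K_a$ meet the interior of $\D$ in the same set $K$. This set is nonempty, closed in the interior, and stable under small positive moves along each $v_a$. The vectors $v_a$ span $H$ and sum to zero, so they span $H$ positively. Hence $K$ is open, and is the whole interior. Now \eqref{eq:claim} gives \eqref{eq:grow}, and Lemma \ref{lem:rigid} gives $X_y=T_y(\xi)$.

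Fix a finite set $Y\subset\D$. For each possible list of values at the points of $Y$, the number of colors having that list differs by $o(n)$ from the number of points $j/n$ having it in the circular model. So the colors can be renumbered to make (1) hold on $Y$ with $o(n)$ exceptions. Let $Y$ become dense slowly. By Lemma \ref{lem:mono}, (1) then holds at all lattice points, with $o(n)$ exceptions at each.

\textit{Step 4: the permutations.} At $y=(1-s)e_a+se_b$, the set $\{T_y=b\}$ is an arc of length $s$ around $a/d$. By \eqref{eq:vertices}, its endpoints move at constant speeds and reach $b/d$ from the two sides at $s=1$. Up to endpoints it is the set $\{r_{ab}\le s\}$. On the other hand, the colors with value $b$ at $(n-m)e_a+me_b$ are the first $m$ entries of $\sigma_{ab}$. Applying (1) at finitely many closely spaced points of each edge gives (2).

\textit{Step 5: the simplices.} By (2) and \eqref{eq:AC}, for all but $o(n)$ colors $j$, the number $x^j_a/n$ is within $o(1)$ of the measure of
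\[
\bigcap_{b\ne a}\{\zeta:r_{ab}(\zeta)>r_{ab}(j/n)\}.
\]
Write $j/n=(k+\lambda)/d$ with $k\in\Z$, ignoring the boundedly many colors for which we cannot have $0<\lambda<1$. Each set in the intersection is an arc with an endpoint at $j/n$. It contains $b/d$, avoids $a/d$, and has length $1-r_{ab}(j/n)$.

If $a\not\equiv k,k+1 \pmod d$, the arcs for $b\equiv k$ and $b\equiv k+1$ leave $j/n$ in opposite directions and are disjoint. If $a\equiv k$, the arcs are nested. The shortest is the one for $b\equiv k+1$, of length $1-\lambda$. Symmetrically, the measure is $\lambda$ if $a\equiv k+1$. So $x^j/n$ is within $o(1)$ of $(1-\lambda)e_k+\lambda e_{k+1}=\Gamma(j/n)$, which is (3).

\textit{Step 6: the cells.} Suppose another Hamiltonian cycle accounted for a positive proportion of the cells along a further subsequence. Steps 1--5 would apply to it as well, and the simplices would be spread evenly along two different polygons. This is impossible. By the first condition of straightness, all but $o(V)$ cells are $\gamma$-cells, which is (4).
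\end{proof}

\section{\textsf{A bottleneck for flips}}

The \emph{flip graph} of $\D_{n-1}\times\D_{d-1}$ has the triangulations as vertices and the bistellar flips as edges. It is connected for $d=3$ \cite{Sa05} and for $d=4$ \cite{Liu}.

\begin{cor}\label{cor:flips}
For every $d\ge4$ there is $c>0$ such that the following holds for large $n$. One can delete a fraction at most $e^{-cn^{d-1}}$ of the vertices of the flip graph so that each remaining component contains at most a fraction $2/(d-1)!$ of all triangulations. Consequently, every Markov chain that moves by flips and preserves the uniform distribution has mixing time $\exp(\Omega(n^{d-1}))$.
\end{cor}

\begin{proof}
Take $\eps=1/(100d)$. For each Hamiltonian cycle $\gamma$, let $\mathcal A_\gamma$ consist of the subdivisions that satisfy Theorem \ref{thm:shape}(3) for some numbering in which $\gamma=(1,\dots,d)$. By symmetry, these $(d-1)!/2$ sets have the same size. Delete the subdivisions that lie in none of them.

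Let $\gamma\ne\gamma'$, and choose an edge of $\gamma$ that is not in $\gamma'$. Count the simplex positions within distance $n/10$ of the midpoint of the corresponding edge of $n\D$. There are at least $n/(10d)-\eps n-1$ for a member of $\mathcal A_\gamma$, and at most $\eps n$ for a member of $\mathcal A_{\gamma'}$.

The relative order of $i$ and $j$ in $\sigma_{ab}$ records the diagonal of the square face $ij\times ab$ of the product. A flip changes this diagonal only if its circuit is that square. By \eqref{eq:AC}, a flip therefore moves at most two simplices. So for large $n$ the sets $\mathcal A_\gamma$ are disjoint and no flip joins two of them. This proves the first statement.

For the second, start the chain from the uniform distribution on $\mathcal A_\gamma$. At each time it is at a deleted vertex with probability $O(e^{-cn^{d-1}})$. Until it visits such a vertex it stays in $\mathcal A_\gamma$, whose stationary probability is at most $1/3$.
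\end{proof}

\begin{remark}
Theorem \ref{thm:shape} allows $o(n)$ exceptional simplices. We do not know whether, in a typical subdivision, every simplex is within distance $o(n)$ of the polygon. Our counting only detects changes of order $n^{d-1}$ in the logarithm of the number of subdivisions, which is too coarse to see a single color.
\end{remark}

\end{document}
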